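# The Pucci–Serrin conjecture and the sharp Brezis–Nirenberg threshold in the ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the 1990 conjecture of Pucci and Serrin that the critical dimensions of the polyharmonic operator $(-\Delta)^k$ are exactly $2k<n<4k$. No assumption is made on the sign or the energy of the solutions, and the nonexistence threshold we obtain is optimal. For every real order $s>0$ we also determine exactly when the Brezis–Nirenberg problem for $(-\Delta)^s$ in a ball has a positive radial solution. For $0<s<1$ and $n\ge2$ we prove the fractional analogue of the conjecture.

## 1. Introduction

Let $B\subset\mathbb R^n$ be the unit ball, let $s>0$ and $n>2s$, and put
$$a=\frac{n-2s}{2},\qquad p=\frac{n+2s}{n-2s}.$$
We study the problem
$$(-\Delta)^su=\lambda u+|u|^{p-1}u\ \text{ in }B,\qquad u=0\ \text{ in }\mathbb R^n\setminus B.\tag{P}$$
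Solutions are weak solutions in $\widetilde H^s(B)=\{u\in H^s(\mathbb R^n):u=0\text{ a.e. outside }B\}$. For an integer $s=k$ this space is $H^k_0(B)$, and (P) is the polyharmonic Dirichlet problem. We write $\lambda_1$ for the first radial eigenvalue of $(-\Delta)^s$ in $\widetilde H^s(B)$.

Existence theorems for critical problems often require the lower order term to exceed a threshold. An example is the theorem of Autuori, Fiscella and Pucci [1] for fractional Kirchhoff equations. The basic question is whether such a threshold is really present, and where it lies. For (P) with $s=1$, $n=3$, Brezis and Nirenberg [5] answered it: there is no nontrivial radial solution for $\lambda\le\pi^2/4$, and there is a positive one for $\pi^2/4<\lambda<\lambda_1$.

Pucci and Serrin [19] call a dimension $n$ *critical* if (P) has no nontrivial radial solution for all sufficiently small $\lambda>0$.

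**Conjecture** (Pucci–Serrin [19]). *For $s=k\in\mathbb N$, the critical dimensions are exactly $2k<n<4k$.*

### Previous results

For integer order, the following was known.

- The dimensions $n\ge4k$ are not critical. For $2k<n<4k$, positive solutions exist in some interval $(\bar\lambda,\lambda_1)$. See [8, 11, 19] and [10, Chapter 7].
- Pucci and Serrin [19] proved the conjecture for $k=2$, and showed that $n=2k+1$ is always critical. Bernis and Grunau [3] and Grunau [12] reached the dimensions $n\le 2k+5$ of the conjectured range.
- Grunau [13] proved the conjecture for *positive* solutions.
- Lazzo and Schmidt [16] excluded nontrivial radial solutions for $\lambda=0$.
- Robert [20] proved the conjecture for solutions obeying a *prescribed energy bound*, with a threshold that depends on the bound. The recent compactness theory of Carletti and Premoselli [6] also assumes bounded energy.

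For $0<s<1$, Servadei and Valdinoci [22] proved existence for $0<\lambda<\lambda_1$ if $n\ge4s$, and for $\lambda<\lambda_1$ close enough to $\lambda_1$ if $n<4s$. De Nitti and König [7] characterized, in terms of the Robin function, when the associated quotient has a *minimizer*. This does not exclude other solutions. Musina and Nazarov [18] studied the noncritical dimensions for arbitrary real order. To my knowledge, in the range $2s<n<4s$ the exact existence interval for positive solutions was known only for $s=1$.

### New results

From now on $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ denote the norm of $L^2(0,\infty)$ and the integral pairing on $(0,\infty)$. In convolutions, functions on $(0,\infty)$ are extended by zero. For $t>0$ set
$$\kappa(t)=c_s\,e^{-at}(1-e^{-2t})^{s-1},\quad c_s=\frac{2^{1-s}}{\Gamma(s)},\qquad \kappa_*(t)=\kappa(t)+2a\int_0^te^{a(t-\tau)}\kappa(\tau)\,d\tau .$$
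Put $K\eta=\kappa*\eta$ and $L\eta=\kappa_**\eta$, and define
$$\lambda_*=\lambda_*(n,s)=\inf_{0\ne\eta\in L^2(0,\infty)}\frac{\|\eta\|^2}{\|e^{-st}L\eta\|^2}.\tag{1}$$
We check in Section 2 that $\lambda_*<\lambda_1$, that $\lambda_*=0$ if $n\ge4s$, and that
$$\lambda_*\ge 4^s\left(\frac{4s-n}{n}\cdot\frac{\Gamma(n/4+s)}{\Gamma(n/4)}\right)^2>0\qquad\text{if }2s<n<4s.\tag{2}$$

**Theorem 1 (the conjecture, with the optimal constant).** *Let $s=k\in\mathbb N$ and $n>2k$. Then (P) has no nontrivial radial solution for $\lambda\le\lambda_*$, and it has a positive radial solution for $\lambda_*<\lambda<\lambda_1$. In particular, the critical dimensions are exactly $2k<n<4k$.*

**Theorem 2 (the exact interval, for every order).** *Let $s>0$ be real and $n>2s$. Then (P) has a positive radial solution if and only if $\lambda_*<\lambda<\lambda_1$.*

**Theorem 3 (fractional critical dimensions).** *Let $0<s<1$ and $2\le n<4s$. If (P) has a nontrivial radial solution, possibly sign-changing, then*
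$$\lambda\ge\frac{2s}{n}\,4^s\,\frac{\Gamma(n/4+s)}{|\Gamma(n/4-s)|}>0 .$$
*Hence, for $0<s<1$, a dimension $n\ge2$ is critical if and only if $n<4s$.*

In Theorem 2 the new point is nonexistence on all of $(0,\lambda_*]$. The existence half follows the classical variational scheme, and we include it to show that the two thresholds coincide. For $\lambda\ge0$, bounded positive solutions are automatically radial when $0<s<1$ [15] or $s\in\mathbb N$ [2].

For $s=k$, formula (1) becomes
$$\lambda_*=\inf\frac{\int_0^\infty\big|(\partial_t-a)\prod_{j=1}^{k-1}(\partial_t+a+2j)\,\zeta\big|^2dt}{\int_0^\infty e^{-2kt}\zeta^2\,dt},\qquad \zeta(0)=\dots=\zeta^{(k-1)}(0)=0.$$
For $k=1$, $n=3$, the substitution $\zeta=e^{t/2}y(e^{-t})$ turns this quotient into $\int_0^1y'^2/\int_0^1y^2$ with $y(1)=0$. We recover $\lambda_*=\pi^2/4$. For second order operators, thresholds of this weighted eigenvalue type appear in Jannelli [14].

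The results transfer to the Kirchhoff equation
$$M\big(\|(-\Delta)^{s/2}u\|_{L^2}^2\big)(-\Delta)^su=\mu u+|u|^{p-1}u$$
in $B$. If $m>0$ is the value of $M$ at a solution $u$, then $m^{-1/(p-1)}u$ solves (P) with $\lambda=\mu/m$. So if $\inf M>0$, there is no positive radial solution for $\mu\le\lambda_*\inf M$.

We do not claim that the constant in Theorem 3 is optimal. We also do not treat sign-changing solutions when $n=1$, or when $s>1$ is not an integer.

### Method

Theorem 1 rests on two ideas.

1. An exact identity with a nonlocal multiplier excludes positive solutions for all $\lambda\le\lambda_*$ (Section 3).
2. For integer order, every nontrivial radial solution with parameter $\lambda>0$ produces a *positive* solution with some parameter in $(0,\lambda]$ (Section 5).

The second step counts sign changes by Rolle's theorem, in the tradition of the oscillation theory of two-term equations [9]. No blow-up analysis is needed.

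## 2. Reduction to the half-line

To a radial function $u$ we associate its Emden–Fowler transform $v(t)=e^{-at}u(e^{-t})$. Let $\sigma=|\mathbb S^{n-1}|$ and
$$A(z)=2^s\,\frac{\Gamma\big(s+\frac{a+z}2\big)}{\Gamma\big(\frac{a+z}2\big)} .$$
We use the classical Mellin diagonalization of $(-\Delta)^s$ (see [24]). It says that $u\mapsto v$ is an isomorphism from the radial part of $\dot H^s(\mathbb R^n)$ onto $H^s(\mathbb R)$, and that
$$\int_{\mathbb R^n}|(-\Delta)^{s/2}u|^2dx=\frac{\sigma}{2\pi}\int_{\mathbb R}|A(i\xi)|^2|\hat v(\xi)|^2d\xi .\tag{3}$$
Euler's beta integral gives
$$\int_0^\infty e^{-zt}\kappa(t)\,dt=\frac1{A(z)},\qquad \operatorname{Re}z>-a.\tag{4}$$

In $\operatorname{Re}z\ge0$ the function $A$ is holomorphic, and $|A(z)|$ is comparable to $(1+|z|)^s$. Hence $w\mapsto\kappa*w$ is an isomorphism from $L^2(\mathbb R)$ onto $H^s(\mathbb R)$. By the Paley–Wiener theorem, $\kappa*w$ vanishes on $t<0$ if and only if $w$ does.

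The radial functions $u\in\widetilde H^s(B)$ therefore correspond bijectively to the functions $w\in L^2(0,\infty)$, through $v=Kw$. Moreover,
$$\int_{\mathbb R^n}|(-\Delta)^{s/2}u|^2=\sigma\|w\|^2,\qquad\int_Bu^2=\sigma\|e^{-st}v\|^2,\qquad\int_B|u|^{p+1}=\sigma\int_0^\infty|v|^{p+1}.$$
Write $\check\kappa(t)=\kappa(-t)$ and $K^*y(t)=\int_0^\infty\kappa(\tau)y(t+\tau)\,d\tau$. For radial $u$ it suffices to test (P) with radial functions. So $u$ solves (P) if and only if, on $(0,\infty)$,
$$v=Kw,\qquad w=K^*F,\qquad F=\lambda e^{-2st}v+|v|^{p-1}v.\tag{5}$$

For $y\in W^{1,1}(0,\infty)$ we shall use the elementary rules
$$(Ky)'=y(0)\kappa+Ky',\qquad (K^*y)'=K^*y',\qquad\langle y,\kappa\rangle=K^*y(0),\qquad\langle y,y'\rangle=-\tfrac12y(0)^2.\tag{6}$$

**The constants.** We have $\lambda_1=\inf\|w\|^2/\|e^{-st}Kw\|^2$, and the infimum is attained by Rellich's theorem. Since $\kappa>0$, there is a minimizer $w_1\ge0$. With $v_1=Kw_1$ it satisfies $w_1=\lambda_1K^*(e^{-2st}v_1)$, so $w_1,v_1>0$. As $Lw_1>Kw_1$, we get $\lambda_*<\lambda_1$.

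If $n\ge4s$, that is $a\ge s$, then $\|e^{-st}L\eta\|=\infty$ for every nonzero $\eta\ge0$, because $\kappa_*(t)\ge ce^{at}$ for large $t$. Thus $\lambda_*=0$. If $a<s$, then (4) gives
$$\|e^{-st}\kappa_*\|_{L^1}=\frac{s+a}{(s-a)A(s)},$$
and Young's inequality yields (2).

**Lemma 4.** *Let $u$ be a radial solution of (P). Then $u$ is bounded, $v,w,F\in W^{1,1}(0,\infty)$, and $v(0)=0$. With $\beta=w(0)$ and $I=\|e^{-st}v\|^2$, we have*
$$\beta^2=2s\lambda I.\tag{7}$$

Identity (7) is the radial form of the Pohozaev identity; compare [19, 21].

*Proof.* **Boundedness.** By (5), $|v|\le\kappa*\check\kappa*|F|$. By (3), convolution with $\kappa*\check\kappa$ represents the Riesz potential $\mathcal I=(-\Delta)^{-s}$. Hence
$$|u|\le\mathcal I(V|u|),\qquad V=(|\lambda|+|u|^{p-1})\mathbf 1_B\in L^{n/2s}.$$
Fix $q\in[p+1,\infty)$. By the Hardy–Littlewood–Sobolev inequality, for large $M$ the operator $\mathcal Tg=\mathcal I(V\mathbf 1_{\{V>M\}}g)$ has norm at most $1/2$ on both $L^{p+1}(B)$ and $L^q(B)$. Iteration gives $|u|\le M\sum_{j\ge0}\mathcal T^j\mathcal I|u|$. So $u\in L^q(B)$ whenever $\mathcal I|u|\in L^q(B)$.

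Finitely many such steps give $u\in L^q$ for all $q<\infty$, and then $u\in L^\infty$. Since $ap=a+2s$, it follows that
$$|v|\le Ce^{-at},\qquad |F|+|w|\le Ce^{-(a+2s)t}.$$

**Differentiability.** Extend $v,w,F$ by zero. For $0\le\alpha<1$, let $\mathcal N^\alpha$ be the set of $g\in L^1(\mathbb R)$ with $\|g(\cdot+h)-g\|_{L^1}=O(|h|^\alpha)$. Fix an irrational $\varepsilon\in(0,\min\{s,1\})$. Then $\kappa\in\mathcal N^\varepsilon$.

Suppose $v\in\mathcal N^\alpha$. Since all the functions involved are bounded, $F$ and $w=\mathbf 1_{\{t>0\}}(\check\kappa*F)$ lie in $\mathcal N^\alpha$. So the second differences of $v=\kappa*w$ are $O(|h|^{\alpha+\varepsilon})$ in $L^1$. That is, $v$ lies in the Besov space $B^{\alpha+\varepsilon}_{1,\infty}(\mathbb R)$. This space equals $\mathcal N^{\alpha+\varepsilon}$ if $\alpha+\varepsilon<1$, and it embeds in $W^{1,1}(\mathbb R)$ if $\alpha+\varepsilon>1$ [23].

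Starting from $\alpha=0$, we obtain $v\in W^{1,1}(\mathbb R)$. Hence $v(0)=0$ and $F,w\in W^{1,1}(0,\infty)$.

**The identity.** Integration by parts gives $\langle F,v'\rangle=s\lambda I$. On the other hand, (5) and (6) give $\langle F,v'\rangle=\beta^2+\langle w,w'\rangle=\beta^2/2$. ∎

In particular, there is no nontrivial radial solution for $\lambda<0$.

**Lemma 5.** *Let $\eta$ be positive, bounded and continuous on $(0,\infty)$. Assume either that $s\ge1$, or that $e^{(a+2s)t}\eta(t)$ is nondecreasing. Then $e^{at}K\eta(t)$ is strictly increasing.*

*Proof.* We have
$$e^{at}K\eta(t)=c_s\int_0^t\big(1-e^{-2(t-\tau)}\big)^{s-1}e^{a\tau}\eta(\tau)\,d\tau,$$
which settles the case $s\ge1$. In the other case write $\eta(\tau)=e^{-(a+2s)\tau}E(e^{-\tau})$, with $E$ positive and nonincreasing. With $r=e^{-t}$, the substitution $y=e^{-2\tau}-r^2$ gives
$$e^{at}K\eta(t)=\frac{c_s}2\int_0^{1-r^2}y^{s-1}E\big(\sqrt{y+r^2}\big)\,dy .$$
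This is strictly decreasing in $r$. ∎

## 3. Sharp nonexistence of positive solutions

**Proposition 6.** *If (P) has a positive radial solution, then $\lambda_*<\lambda<\lambda_1$.*

*Proof.* We have $\langle F,v_1\rangle=\langle w,w_1\rangle=\lambda_1\langle e^{-2st}v,v_1\rangle$. Therefore
$$(\lambda_1-\lambda)\langle e^{-2st}v,v_1\rangle=\langle v^p,v_1\rangle>0,$$
and so $\lambda<\lambda_1$.

By (7), $\lambda\ge0$. Hence $F>0$ and $\beta>0$, and (7) gives $\lambda>0$. This finishes the proof when $n\ge4s$. Assume from now on that $n<4s$.

**Step 1: the multiplier.** Set
$$g=\lambda e^{-2st}v,\qquad\gamma=K^*g,\qquad J(t)=\int_0^\infty e^{a\tau}\gamma(t+\tau)\,d\tau,\qquad\eta=\gamma+2aJ.$$
These functions are positive, are $O(e^{-(a+2s)t})$, and belong to $W^{1,1}(0,\infty)$. Put $\ell=\eta(0)$. By Fubini's theorem,
$$\eta(t)=\int_0^\infty\kappa_*(\tau)g(t+\tau)\,d\tau .$$
Thus $\eta$ is the image of $\lambda e^{-st}v$ under the adjoint of $e^{-st}L$. By (1),
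$$\|\eta\|^2\le\lambda^2I/\lambda_*.\tag{8}$$
Since $J'=-\gamma-aJ$, we have $\eta'+a\eta=\gamma'-a\gamma$, and also
$$\|\eta\|^2=\|\gamma\|^2-4a\langle J',J\rangle=\|\gamma\|^2+\frac{(\ell-\gamma(0))^2}{2a}.\tag{9}$$
Our multiplier is
$$\psi=(\partial_t+a)K\eta=\ell\kappa+K(\gamma'-a\gamma)\in L^1(0,\infty).$$

**Step 2: the identity.** By (5), (6) and $\langle v,g'\rangle=-s\lambda I$,
$$\langle F,\psi\rangle=\ell\beta+\langle w,\gamma'-a\gamma\rangle=\ell\beta+\langle v,g'-ag\rangle=\ell\beta-(s+a)\lambda I.$$
By (6) and (9),
$$\langle g,\psi\rangle=\ell\gamma(0)-\tfrac12\gamma(0)^2-a\|\gamma\|^2=\tfrac12\ell^2-a\|\eta\|^2.$$
Subtract these equalities, and use $F-g=v^p$ and $s\lambda I=\beta^2/2$. The result is
$$\boxed{\ \langle v^p,\psi\rangle+\tfrac12(\beta-\ell)^2=a\big(\|\eta\|^2-\lambda I\big).\ }\tag{10}$$

**Step 3: the sign.** We claim that Lemma 5 applies to $\eta$. This is clear for $s\ge1$. For $0<s<1$, a bounded positive weak solution of $(-\Delta)^su=f(u)$ in $\widetilde H^s(B)$, with $f$ locally Lipschitz, is radially decreasing [15]. Hence
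$$e^{(a+2s)t}\eta(t)=\lambda\int_0^\infty\kappa_*(\tau)e^{-(a+2s)\tau}u(e^{-t-\tau})\,d\tau$$
is nondecreasing in $t$, which proves the claim.

It follows that $\psi=e^{-at}(e^{at}K\eta)'$ is nonnegative and not a.e. zero. So the left side of (10) is positive. By (8),
$$0<a\lambda I\,(\lambda/\lambda_*-1),$$
which means $\lambda>\lambda_*$. ∎

## 4. Existence above the threshold

**Proposition 7.** *If $\lambda_*<\lambda<\lambda_1$, then (P) has a positive radial solution.*

*Proof.* We follow the scheme of [5]. Let $S$ be the best constant in
$$S\|\kappa*w\|^2_{L^{p+1}(\mathbb R)}\le\|w\|^2_{L^2(\mathbb R)}.$$
Put
$$\mathcal Q(w)=\|w\|^2-\lambda\|e^{-st}Kw\|^2,\qquad S_\lambda=\inf_{0\neq w\in L^2(0,\infty)}\frac{\mathcal Q(w)}{\|Kw\|_{p+1}^2}.$$
Since $\lambda<\lambda_1$, we have $S_\lambda>0$. We first show that $S_\lambda<S$.

**The bubble.** By Lieb's theorem [17], the Sobolev inequality in $\dot H^s(\mathbb R^n)$ has the extremal $(1+|x|^2)^{-a}$. So $S$ is attained at a function $\omega$ with $\kappa*\omega=W=c(\cosh t)^{-a}$. Choose $c>0$ so that the Euler–Lagrange equation reads $\omega=\check\kappa*W^p$. Then
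$$E_0:=\int_{\mathbb R}\omega^2=\int_{\mathbb R}W^{p+1},\qquad S=E_0^{(p-1)/(p+1)}.$$
Since $e^{-a\tau}W^p(\tau)\le Ce^{-2s|\tau|}$, the function
$$e^{-at}\omega(t)=c_s\int_t^\infty\big(1-e^{-2(\tau-t)}\big)^{s-1}e^{-a\tau}W^p(\tau)\,d\tau$$
is bounded and has a limit $b>0$ as $t\to-\infty$. Thus $\omega_T=b^{-1}e^{aT}\omega(\cdot-T)$ satisfies $0<\omega_T\le Ce^{at}$, and $\omega_T\to e^{at}$ pointwise as $T\to\infty$.

For $w\in L^2(0,\infty)$, Hölder's inequality gives
$$\langle w,\omega(\cdot-T)\rangle^2=\langle Kw,W^p(\cdot-T)\rangle^2\le E_0\,S\,\|Kw\|_{p+1}^2.$$
Consequently
$$\|w\|^2-S\|Kw\|_{p+1}^2\le\operatorname{dist}_{L^2(\mathbb R)}(w,\mathbb R\omega_T)^2\le\|w-\omega_T\|^2_{L^2(\mathbb R)}.\tag{11}$$

**The test function.** Since $\lambda>\lambda_*$ and $\kappa_*>0$, there is a nonnegative $\eta\in C_c(0,\infty)$ with $\|\eta\|^2<\lambda\|e^{-st}L\eta\|^2\le\infty$. Normalize it so that $2a\int_0^\infty e^{-at}\eta=1$, and put
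$$H(t)=\int_t^\infty e^{a(t-\tau)}\eta(\tau)\,d\tau,\qquad\varphi=\eta-2aH\qquad(t>0).$$
Then $H'=aH-\eta$ and $H(0)=1/(2a)$. Hence
$$\|\varphi\|^2=\|\eta\|^2+4a\langle H',H\rangle=\|\eta\|^2-\frac1{2a}.$$
Also $e^{at}+\varphi=\eta+2a\int_0^te^{a(t-\tau)}\eta(\tau)\,d\tau$, so that $K(e^{at}+\varphi)=L\eta$.

Take $w_T=(\omega_T+\varphi)\mathbf 1_{\{t>0\}}$. By dominated convergence,
$$\|w_T-\omega_T\|^2_{L^2(\mathbb R)}\to\|\varphi\|^2+\frac1{2a}=\|\eta\|^2,\qquad Kw_T\to L\eta\ \text{ pointwise}.$$
By (11) and Fatou's lemma,
$$\limsup_{T\to\infty}\big(\mathcal Q(w_T)-S\|Kw_T\|_{p+1}^2\big)\le\|\eta\|^2-\lambda\|e^{-st}L\eta\|^2<0 .$$
Hence $S_\lambda<S$.

**The minimizer.** Replacing $w$ by $|w|$ does not increase the quotient. So there is a minimizing sequence $w_j\ge0$ with $\|Kw_j\|_{p+1}=1$ and $w_j\rightharpoonup w$. By Rellich's theorem we may assume that $e^{-st}Kw_j\to e^{-st}Kw$ in $L^2$ and almost everywhere.

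Let $m=\|Kw\|_{p+1}^{p+1}\le1$. The Brezis–Lieb lemma [4] gives $\|K(w_j-w)\|_{p+1}^{p+1}\to1-m$. Therefore
$$S_\lambda\ge\mathcal Q(w)+S(1-m)^{2/(p+1)}\ge S_\lambda m+S(1-m).$$
Thus $m=1$ and $w\ge0$ is a minimizer. A positive multiple of $w$ solves (5), and (5) shows that the corresponding $v$ is positive. ∎

Propositions 6 and 7 prove Theorem 2.

## 5. Sign-changing solutions: proof of the conjecture

In this section $s=k\in\mathbb N$ and $a_j=a+2j$. By Lemma 4 and elliptic regularity [10, Chapter 2], radial solutions of (P) belong to $C^{2k}(\overline B)$.

For a radial function $D\in C^{2k}(\overline B)$ define $y_j=y_j[D]$ on $[0,\infty)$ by
$$y_0(t)=e^{-at}D(e^{-t}),\qquad y_{j+1}=(\partial_t+a_j)y_j,\qquad y_{k+j+1}=(a_j-\partial_t)y_{k+j}\qquad(0\le j<k).$$
All these functions are bounded, and
$$y_{2k}(t)=e^{-(a+2k)t}\big((-\Delta)^kD\big)(e^{-t}).\tag{12}$$
Indeed, both sides are constant coefficient operators applied to $y_0$. For $D=r^\mu$, both multiply $y_0$ by $\prod_{j<k}(2j-\mu)(\mu+n-2-2j)$.

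Since $A(z)=\prod_{j<k}(z+a_j)$, we have $\kappa=e^{-a_0t}*\dots*e^{-a_{k-1}t}$ on the half-line. So if $y_0=Kw$, then
$$y_j=e^{-a_jt}*\dots*e^{-a_{k-1}t}*w\quad(0\le j<k),\qquad y_k=w.\tag{13}$$

**Lemma 8 (oscillation lemma).** *Let $D\in C^{2k}(\overline B)$ be radial and not identically zero. Suppose that $(-\Delta)^kD=qD$, where $q$ is bounded and $q>0$ wherever $D\ne0$.*

*(i) If $y_j(0)\ge0$ for $0\le j<k$, then $D$ does not vanish at the centre of $B$.*

*(ii) If $y_j(0)=0$ for $0\le j<k$, then $y_k(0)\ne0$.*

*Proof.* **Step 1: $D(r)$ has finitely many zeros in $[0,1]$.** Suppose that zeros accumulate at some $r_0>0$. Then the derivatives of $D$ of order less than $2k$ vanish at $r_0$. Uniqueness for linear ordinary differential equations gives $D\equiv0$, which is excluded.

Near the origin, integrating the radial Laplacian $k$ times gives
$$D(r)=P(r^2)+O\Big(r^{2k}\max_{[0,r]}|D|\Big),$$
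where $P$ is a polynomial of degree less than $k$. If $P=0$, then $D$ vanishes near $0$, which we have just excluded. So $P\ne0$, and its lowest term dominates for small $r>0$. Thus zeros do not accumulate at $0$ either.

**Step 2: a signed count.** For a continuous function $y$ on $(0,\infty)$, let $N(y)$ be the supremum of the integers $m\ge0$ for which there are points
$$0<t_1<\dots<t_m\qquad\text{with}\qquad(-1)^iy(t_i)>0\quad(1\le i\le m).$$
Note that the pattern must begin with a *negative* value. By Step 1, (12) and the assumption on $q$,
$$N(y_{2k})=N(y_0)<\infty,\qquad N(-y_{2k})=N(-y_0)<\infty.\tag{14}$$

Let $Y\in C^1[0,\infty)$. The following three rules hold.

- **(a)** If $Y(0)\ge0$, then $N(Y')\ge N(Y)$.
- **(b)** If $Y(\infty)=0$, then $N(-Y')\ge N(Y)$.
- **(c)** If $Y(0)\ge0$, $Y(\infty)=0$ and $Y\not\equiv0$, then $N(Y')\ge N(Y)+1$.

To see this, take points $t_1<\dots<t_m$ as above for $Y$, with $m\ge1$. For $1\le i<m$, the derivative $Y'$ takes the sign $(-1)^{i+1}$ somewhere in $(t_i,t_{i+1})$. If $Y(0)\ge0$, it is negative somewhere in $(0,t_1)$. If $Y(\infty)=0$, it takes the sign $(-1)^{m+1}$ somewhere in $(t_m,\infty)$. This proves the rules when $N(Y)\ge1$.

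If $N(Y)=0$, only (c) needs proof. In that case $Y$ is positive somewhere and tends to $0$, so $Y'$ is negative somewhere.

Now apply (a) to $e^{a_jt}y_j$, and apply (b) to $\pm e^{-a_jt}y_{k+j}$, for $0\le j<k$. Under the hypothesis of either (i) or (ii), we obtain
$$N(y_0)\le N(y_1)\le\dots\le N(y_k),\qquad N(\pm y_k)\le N(\pm y_{k+1})\le\dots\le N(\pm y_{2k}).\tag{15}$$

**Step 3: proof of (i).** Suppose that $D$ vanishes at the centre. Then $e^{at}y_0(t)=D(e^{-t})\to0$ as $t\to\infty$, so (c) gives $N(y_1)\ge N(y_0)+1$. By (15), $N(y_{2k})\ge N(y_0)+1$. This contradicts (14).

**Step 4: proof of (ii).** Replacing $D$ by $-D$ if necessary, assume that $N(y_0)\ge N(-y_0)$. Then $N(y_k)\ge N(y_0)\ge1$. Suppose that $y_k(0)=0$. Rule (c), applied to $e^{-at}y_k$, gives $N(-y_{k+1})\ge N(y_0)+1$. By (14) and (15), $N(-y_0)\ge N(y_0)+1$, a contradiction. ∎

For $k=1$, a sign-changing radial solution can be restricted to its innermost nodal ball, which gives a solution of one sign. For $k\ge2$, restriction destroys the Dirichlet conditions. The next proposition replaces that argument.

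**Proposition 9.** *Let $\lambda>0$. If (P) has a nontrivial radial solution, then it has a positive radial solution for some parameter $\lambda'\in(0,\lambda]$.*

*Proof.* Let $u$ be the given solution, and write $f(z)=\lambda z+|z|^{p-1}z$. By (13), $y_j[u](0)=0$ for $j<k$. Lemma 8(i) gives $u(0)\ne0$, and we may assume that $\alpha:=u(0)>0$.

**Step 1: a positive solution with the same central value, on some ball.** Let $\mathcal G$ be the Dirichlet solution operator of $(-\Delta)^k$ on the continuous radial functions on $\overline B$. It is compact, by elliptic regularity. The Emden–Fowler transform of $\mathcal Gh$ is $K\tilde w$, where
$$\tilde w=K^*\big(e^{-(a+2k)t}h(e^{-t})\big).$$
If $h\ge0$ and $h(0)>0$, then $\tilde w>0$. In that case $\mathcal Gh$ is positive in $B$ and, by Lemma 5, radially decreasing. Moreover, by (13),
$$y_j[\mathcal Gh](t)>0\qquad\text{for }t>0,\ 0\le j<k.\tag{16}$$

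For $\varepsilon\in(0,1)$ consider the map
$$z\mapsto\alpha\,\frac{\mathcal G(f(z)+\varepsilon)}{\mathcal G(f(z)+\varepsilon)(0)}.$$
It is continuous and compact. It maps the closed convex set of continuous radial functions with $0\le z\le\alpha$ into itself. Schauder's theorem gives $z_\varepsilon$ in this set and $\nu_\varepsilon>0$ with
$$z_\varepsilon=\nu_\varepsilon\,\mathcal G(f(z_\varepsilon)+\varepsilon),\qquad z_\varepsilon(0)=\alpha.$$
Test this equation with the positive first radial eigenfunction. Since $f(z_\varepsilon)\ge\lambda z_\varepsilon$, we get $\nu_\varepsilon\le\lambda_1/\lambda$.

By compactness we can pass to the limit along a sequence $\varepsilon\to0$. We obtain $z\ge0$ and $\nu\ge0$ with
$$z=\nu\,\mathcal Gf(z),\qquad z(0)=\alpha.$$
Necessarily $\nu>0$. Also $z>0$ in $B$ and $z\in C^{2k}(\overline B)$.

Put $R=\nu^{1/(2k)}$ and $Z(x)=z(x/R)$. Then $Z$ is a positive solution of the Dirichlet problem for $(-\Delta)^kZ=f(Z)$ in the ball of radius $R$, and $Z(0)=u(0)$.

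**Step 2: $R\le1$.** Suppose that $R>1$, and let $D=Z-u$ on $\overline B$. Since $f$ is locally Lipschitz and $f'\ge\lambda$, we have $(-\Delta)^kD=qD$ with $q$ bounded and $q\ge\lambda$. By (16),
$$y_j[D](0)=y_j[Z](0)=R^a\,y_j[z](\log R)>0\qquad(0\le j<k).$$
In particular $D\not\equiv0$. But $D$ vanishes at the centre, which contradicts Lemma 8(i).

Hence $\nu\le1$. The positive function $\nu^{1/(p-1)}z$ solves (P) with parameter $\lambda'=\nu\lambda\in(0,\lambda]$. ∎

**Proof of Theorem 1.** Let $u$ be a nontrivial radial solution. By (7), $\lambda\ge0$.

If $\lambda=0$, then (7) and (13) give $y_k[u](0)=\beta=0$. This contradicts Lemma 8(ii) with $q=|u|^{p-1}$. (This case is due to Lazzo and Schmidt [16].)

So $\lambda>0$, and Propositions 9 and 6 give $\lambda\ge\lambda'>\lambda_*$. Existence for $\lambda_*<\lambda<\lambda_1$ is Proposition 7. Finally, $\lambda_*>0$ exactly when $n<4k$. ∎

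## 6. Sign-changing solutions of fractional order

The counting argument is not available for $0<s<1$. We use a weighted Pohozaev identity instead.

**Proof of Theorem 3.** Let $u$ be a nontrivial radial solution. By (7), $\lambda\ge0$. Put
$$\theta=\frac{2s^2}{n},\qquad z=e^{-st}v,\qquad y=e^{-st}w,\qquad G=e^{-st}F,\qquad\kappa_\pm=e^{\pm st}\kappa.$$
Then $y(0)=\beta$ and $\|z\|^2=I$. System (5) becomes
$$z=\kappa_-*y,\qquad y(t)=\int_0^\infty\kappa_+(\tau)G(t+\tau)\,d\tau.$$
We compute $X=\langle G,z'+\theta z\rangle$ in two ways.

**Step 1: the nonlinear side.** Integration by parts gives
$$X=\lambda(s+\theta)\|e^{-st}z\|^2+\Big(\frac{2s}{p+1}-s+\theta\Big)\int_0^\infty e^{-2st}|v|^{p+1}dt.$$
The last coefficient vanishes, since $2/(p+1)=1-2s/n$. Hence $X\ge0$.

**Step 2: an auxiliary kernel.** For $\zeta\ge0$ put $x=\zeta/2+n/4$. Gauss's summation formula gives
$$\rho(\zeta):=\frac{A(\zeta-s)}{A(\zeta+s)}=\frac{\Gamma(x)^2}{\Gamma(x-s)\Gamma(x+s)}=\sum_{m\ge0}\frac{(s)_m(-s)_m}{m!\,(x)_m},$$
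where $(x)_m$ is the rising factorial. We also have
$$\frac1{(x)_{m+1}}=\frac2{m!}\int_0^\infty e^{-2xt}(1-e^{-2t})^m\,dt.$$
Therefore $\rho(\zeta)=1-\int_0^\infty e^{-\zeta t}Q(t)\,dt$, where
$$Q(t)=2s^2e^{-nt/2}\,\Phi(1-e^{-2t}),\qquad\Phi(\xi)=\sum_{m\ge0}\phi_m\xi^m,\qquad\phi_m=\frac{(1+s)_m(1-s)_m}{m!\,(m+1)!}>0.$$
By (4) and uniqueness of Laplace transforms,
$$\kappa_-=\kappa_+-Q*\kappa_+.\tag{17}$$

The coefficients satisfy
$$(m+1)\phi_{m+1}-m\phi_m=\frac{1-s^2}{m+2}\,\phi_m.$$
Hence $2(1-\xi)\Phi'(\xi)\le(1-s^2)\Phi(\xi)$ on $[0,1)$. Because $n\ge2$, this gives
$$\frac{Q'}{Q}\le-\frac n2+1-s^2\le-s^2\le-\theta.$$
So $Q'+\theta Q\le0$, and consequently
$$\|Q'+\theta Q\|_{L^1}=Q(0)-\theta\int_0^\infty Q=Q(0)-\theta\big(1-\rho(0)\big).\tag{18}$$

**Step 3: the linear side.** By (17) and Fubini's theorem,
$$h(t):=\int_0^\infty\kappa_-(\tau)G(t+\tau)\,d\tau=y(t)-\int_0^\infty Q(\tau)y(t+\tau)\,d\tau.$$
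We have $z'=\beta\kappa_-+\kappa_-*y'$ and $(Q*y)'=\beta Q+Q*y'$. Therefore
$$X=\beta h(0)+\langle h,y'+\theta y\rangle=\tfrac12\beta^2+\theta\|y\|^2-\big\langle y,(\partial_t+\theta)(Q*y)\big\rangle.$$
Now
$$(\partial_t+\theta)(Q*y)=Q(0)y+(Q'+\theta Q)*y.$$
By Young's inequality and (18), the last pairing is at least $\theta(1-\rho(0))\|y\|^2$. Together with Step 1 and (7), this gives
$$0\le X\le s\lambda I+\theta\rho(0)\|y\|^2.$$

Since $-1<n/4-s<0$, we have $\rho(0)<0$. Young's inequality and (4) give $\|y\|^2\ge A(s)^2\|z\|^2=A(s)^2I$. Dividing by $sI>0$, we conclude that
$$\lambda\ge\frac\theta s\,|\rho(0)|\,A(s)^2=\frac{2s}n\,4^s\,\frac{\Gamma(n/4+s)}{|\Gamma(n/4-s)|}.$$
The dimensions $n\ge4s$ are not critical, by Theorem 2. ∎
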